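\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\pp{\partial}
\def\tO{\widetilde{\Omega}}
\def\hK{\widehat{K}}
\def\Int{\operatorname{int}}
\def\RE{\operatorname{Re}}

\begin{document}

\title[Planar overdetermined problems with unbounded solutions]
{Rigidity for planar overdetermined elliptic problems with unbounded solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions of
\[
\Delta u+f(u)=0\ \text{ in }\Omega,\qquad
u=0,\quad \frac{\pp u}{\pp\nu}=c\ \text{ on }\pp\Omega,
\]
where $f$ is locally Lipschitz and $\Omega\subset\R^2$ has finitely many
boundary components, exactly one of them unbounded. For $c=1$ we show that
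$\Omega$ is a half-plane whenever $\nabla u$ is bounded. If $f$ is bounded
and its primitive is bounded below, no condition on $u$ is needed. This
extends a theorem of Ros, Ruiz and Sicbaldi, who assumed $u$ bounded and
$\pp\Omega$ connected. We also show that rigidity fails for $f\equiv-1$,
and that it fails for $c=0$ even among bounded solutions: the exterior of a
parabola is a counterexample.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:[0,+\infty)\to\R$ be locally Lipschitz and let $c\ge0$. One would
like to know for which domains $\Omega\subset\R^n$, with inner unit normal
$\nu$, there is a solution $u\in C^2(\Omega)\cap C^1(\overline\Omega)$ of
\begin{equation}\label{P}
\left\{\begin{array}{ll}
\Delta u+f(u)=0&\text{in }\Omega,\\
u>0&\text{in }\Omega,\\
u=0&\text{on }\pp\Omega,\\
\frac{\pp u}{\pp\nu}=c&\text{on }\pp\Omega.
\end{array}\right.
\end{equation}
If $c>0$, dividing $u$ by $c$ reduces the problem to $c=1$. Serrin
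\cite{Se} proved that balls are the only bounded examples. The study of
unbounded domains has been guided by a question of Berestycki, Caffarelli
and Nirenberg \cite{BCN}.

\medskip
\noindent{\bf Conjecture BCN.} A smooth domain with connected complement in
which \eqref{P} has a bounded solution is a ball, a half-space, a product
$B^k\times\R^{n-k}$, or the complement of one of these.
\medskip

There are counterexamples among perturbed cylinders for $n\ge3$ \cite{Si},
among epigraphs for $n\ge9$ \cite{DPW}, and among exterior domains for
$n\ge2$ \cite{RRS2}. For planar domains with unbounded boundary, Ros, Ruiz
and Sicbaldi gave a positive answer.

\begin{theoremA}[\cite{RRS}]
If $\Omega\subset\R^2$ is of class $C^{1,\alpha}$, $\pp\Omega$ is unbounded
and connected, and \eqref{P} has a bounded solution with $c=1$, then
$\Omega$ is a half-plane and $u$ depends on one variable.
\end{theoremA}

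Boundedness is a real restriction. Put $F(s)=\int_0^sf$. Whenever $F<1/2$
on $[0,+\infty)$, as for $f\equiv0$, the one-dimensional solution is itself
unbounded. Beuvin and Farina \cite[Problem (P)]{BF} ask for natural
conditions that give rigidity of epigraphs for possibly unbounded solutions.

In the plane, the results known to us require a special nonlinearity or a
special geometry. For $f\equiv0$, all domains with finitely many boundary
components were classified by Traizet \cite{Tr}; see also \cite{HHP,KLT}.
The case $f(s)\ge\lambda s$, $\lambda>0$, is settled in \cite{RS}, and
epigraphs with $f$ of Allen--Cahn type in \cite{WW}. For general $f$ and
bounded gradient, rigidity is known if $u$ is monotone in one direction
\cite{FV}, or if $\pp\Omega$ is connected and $\Omega$ lies in a half-plane
\cite{RS}. Other growth conditions are treated in \cite{BF}, for monotone
solutions and for epigraphs bounded from below. For general $f$, none of
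these works reaches a domain whose complement is contained in a wedge.

Our main result assumes neither monotonicity nor any information on the
position of $\Omega$, and it allows holes.

\begin{theorem}\label{main}
Let $\Omega\subset\R^2$ be a $C^{1,\alpha}$ domain whose boundary has
finitely many components, exactly one of them unbounded. Let $u$ solve
\eqref{P} with $c=1$ and $f$ locally Lipschitz. Assume one of the following:
\begin{enumerate}
\item[(a)] $\nabla u$ is bounded;
\item[(b)] $f$ is bounded and $F$ is bounded from below.
\end{enumerate}
Then $\Omega$ is a half-plane and $u$ is parallel, meaning that it is a
function of the distance to $\pp\Omega$.
\end{theorem}

Bounded solutions have bounded gradient (Lemma \ref{grad}), so case (a)
contains Theorem A. Case (b) imposes nothing on $u$; it covers, for example,
every bounded $f\ge0$ and every compactly supported $f$. The number of
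unbounded boundary components cannot be changed: for $f\equiv0$, the exterior
of a disc and the domain of \cite{HHP}, which has two such components,
carry solutions with bounded gradient.

Our second result shows that some condition like (a) or (b) is necessary,
and so is $c\ne0$. We write $d(z)=\operatorname{dist}(z,\pp\Omega)$.

\begin{theorem}\label{examples}
\begin{enumerate}
\item[(i)] For $f\equiv-1$ and $c=1$, problem \eqref{P} is solvable in a
smooth planar domain whose complement is unbounded and strictly convex. The
solution satisfies $d\le u\le d+d^2/2$.
\item[(ii)] For $f(s)=s-1$ and $c=0$, problem \eqref{P} has a solution with
$0<u<2$ in the epigraph $\{(x,y):2x+y^2>0\}$.
\end{enumerate}
\end{theorem}

By (ii), Theorem A is false for $c=0$. After adding dummy variables, we see
that Conjecture BCN, in the formulation of \cite{RS} where $c=0$ is allowed,
fails for epigraphs in every dimension $n\ge2$. The exterior of a parabola
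is a classical example for $f\equiv-1$, $c=0$ \cite{Sa}, but that solution is
unbounded. We do not know the largest growth of $u$, between linear and
quadratic, under which Theorem \ref{main} survives for every $f$.

\medskip

The proof is organized as follows. Section 2 describes, by moving planes,
the part of $\Omega$ inside the convex hull of its complement. Section 3
treats the case in which that hull is a half-plane or the whole plane, with
the tilted moving planes of \cite{KKS,RS}. Section 4 handles $\sup F<1/2$,
a range in which the solutions on balls used in \cite{RRS} are not available
as barriers. There we show that the boundary is convex, and that its finite
total curvature forces its two ends to have the same normal. For
$\sup F\ge1/2$ we follow the plan of \cite{RRS}: a parallel solution is found
at infinity in Section 5, and radial barriers are built in Section 6 and
moved to the boundary in Section 7. Section 6 also reduces (b) to (a).
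Section 8 contains the examples. Theorem A and the classification in
\cite{Tr} are not used.

\section{Preliminary tools}

Until the end of Section 7, $\Omega$ has the topology described in Theorem
\ref{main} and $c=1$. We only require $u\ge0$ in $\Omega$, because limits of
positive solutions could have interior zeros. At such a zero $\nabla u=0$.
The set $\{u>0\}$ is dense in $\Omega$, since otherwise $f(0)=0$ and the
strong maximum principle gives $u\equiv0$. We extend $u$ by $0$ outside
$\Omega$.

Let $\Gamma$ be the unbounded component of $\pp\Omega$, let $\tO$ be the
component of $\R^2\setminus\Gamma$ containing $\Omega$, and let
$K=\R^2\setminus\tO$. Thus $\Omega$ is $\tO$ minus finitely many closed
topological discs, the \emph{holes}. The closed convex hull of $K$ is $\hK$.
We fix compactly supported Lipschitz functions $0\le\eta_n\le1$ with
$\eta_n=1$ on $B_n$ and $\int_{\R^2}|\nabla\eta_n|^2\to0$.

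\subsection{Regularity}
We use the following local estimate \cite[Lemma 2.1]{RRS}.

\begin{lemma}\label{reg}
Suppose that, in a disc of radius $r$ centered on $\pp\Omega$, the domain is
the region above the graph of $\phi\in C^{1,\alpha}$. Suppose that there
$\Delta u=h\in C^{0,\alpha}$, and that $u=0$, $\pp_\nu u=1$ on the graph.
Then the $C^{2,\alpha}$ norms of $u$ and $\phi$ in the concentric disc of
radius $r/2$ are bounded in terms of $r$, $\alpha$ and
$\|u\|_{C^0}+\|h\|_{C^{0,\alpha}}+\|\phi\|_{C^{1,\alpha}}$.
\end{lemma}

In particular $\pp\Omega$ is $C^{2,\alpha}$ and
$u\in C^{2,\alpha}_{loc}(\overline\Omega)$.

\subsection{Pressure and angle}
Set
\[
W=\tfrac12-F,\qquad Q=W(u)-\tfrac12|\nabla u|^2 .
\]
Then $Q\in C^1(\overline\Omega)$ and $Q=0$ on $\pp\Omega$. Away from critical
points, write locally $\nabla u=|\nabla u|(\cos\theta,\sin\theta)$. From
$\nabla Q=(\Delta u)\nabla u-D^2u\,\nabla u$ we get
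\begin{equation}\label{CR}
Q_x=|\nabla u|^2\theta_y,\qquad Q_y=-|\nabla u|^2\theta_x .
\end{equation}
Up to a factor, $Q$ is Modica's function \cite{Mo}, and \eqref{CR} is the
steady Euler system with stream function $u$ and pressure $Q$. For the use of
$\theta$ in that setting, see \cite{HN}.

On $\pp\Omega$ we have $\pp_\nu Q=\Delta u-u_{\nu\nu}=\kappa$, the curvature,
taken positive where the complement of $\Omega$ is convex. By \eqref{CR}, the
field $\nabla Q/|\nabla u|^2$ is divergence free. Hence
\begin{equation}\label{flux}
\int_\Omega\frac{\nabla Q\cdot\nabla\psi}{|\nabla u|^2}
=-\int_{\pp\Omega}\kappa\,\psi
\end{equation}
for every Lipschitz $\psi$ on $\overline\Omega$ whose support is compact and
contains no critical point of $u$.

\subsection{Moving planes}
We put Serrin's method \cite{Se} in a form that allows lateral boundaries.
Let $e$ be a unit vector and $\lambda\in\R$. A point $z\in\overline\Omega$ is
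\emph{$(e,\lambda)$-good} if either $z\cdot e>\lambda$, or
\[
\pp_eu(z)>0\quad\text{and}\quad u(z+te)>u(z)\ \text{ for }
0<t\le2(\lambda-z\cdot e).
\]
It is \emph{weakly $(e,\lambda)$-good} if $u(z+te)\ge u(z)$ for these $t$.
Goodness persists when $\lambda$ decreases. It is an open condition in
$(z,e,\lambda)$; note that $\pp_eu=\nu\cdot e$ on $\pp\Omega$.

\begin{lemma}\label{smp}
Let $N$ be a neighborhood of $z\in\overline\Omega$ such that all points of
$\Omega\cap N$ are weakly $(e,\lambda)$-good. If $z$ is not
$(e,\lambda)$-good, then $\Omega$ and $u$ are symmetric about a line
$\{p\cdot e=\mu\}$ with $\mu\le\lambda$, and $z$ lies in the closure of
$\Omega\cap\{p\cdot e<\mu\}$.
\end{lemma}

\begin{proof}
We have $z\cdot e\le\lambda$. A boundary point with $z\cdot e=\lambda$ and
$\nu=e$ is good, so $z$ is a limit of points of
$\Omega\cap\{p\cdot e<\lambda\}$. Therefore $z$ is weakly good and
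$\pp_eu(z)\ge0$. If $\pp_eu(z)=0$, put $\mu=z\cdot e$. Otherwise
$u(z+te)=u(z)$ for some $0<t\le2(\lambda-z\cdot e)$, and we put
$\mu=z\cdot e+t/2$.

Let $\mathcal R$ be the reflection about $\{p\cdot e=\mu\}$ and let
$A=\Omega\cap N\cap\{p\cdot e<\mu\}$. Then $z\in\overline A$, and
$w=u\circ\mathcal R-u$ is nonnegative in $A$ and vanishes at $z$. As
$\{u>0\}$ is dense in $\Omega$, the open set $\mathcal RA$ lies in
$\overline\Omega$, hence in $\Omega$. So $w$ solves $\Delta w+bw=0$ in $A$,
with $b$ locally bounded in $\overline A$. We claim that $w\equiv0$ in $A$
near $z$.
\begin{itemize}
\item If $z\in\Omega$, use the strong maximum principle when
$z\cdot e<\mu$, and Hopf's lemma when $z\cdot e=\mu$.
\item If $z\in\pp\Omega$ and $z\cdot e<\mu$, then $w\ge0$ gives
$\pp_\nu(u\circ\mathcal R)(z)\ge1$. Thus $\mathcal Rz$ is not an interior
zero, so $\mathcal Rz\in\pp\Omega$ and $\nabla w(z)=0$. Hopf's lemma applies.
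\item If $z\in\pp\Omega$ and $z\cdot e=\mu$, then $e$ is tangent to
$\pp\Omega$. Differentiating $|\nabla u|=1$ gives $u_{e\nu}(z)=0$, so
$\nabla w(z)=0$ and $D^2w(z)=0$. Serrin's corner lemma \cite{Se},
\cite[Lemma S]{GNN} applies.
\end{itemize}
By unique continuation, $w\equiv0$ in a component $A'$ of
$\Omega\cap\mathcal R\Omega$. A point of $\pp A'$ lying in $\Omega$ or in
$\mathcal R\Omega$ would be an interior zero of $u$ or $u\circ\mathcal R$
with gradient of length one. Hence $A'=\Omega=\mathcal R\Omega$.
\end{proof}

\begin{lemma}\label{mp}
Let $H=\{p\cdot e<\lambda\}$, let $G\subset\Omega\cap H$ be open and
bounded, and let $J$ be the closure of $\pp G\cap\Omega\cap H$. If all points
of $J$ are $(e,\lambda)$-good, then so are all points of $\overline G$.
\end{lemma}

\begin{proof}
Otherwise there is a least $\lambda'\le\lambda$ for which some
$z\in\overline G$ is not $(e,\lambda')$-good. Then $z\notin J$, and all
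points of $G$ are weakly $(e,\lambda')$-good. Choose a neighborhood $N$ of
$z$, disjoint from $J$, with $\Omega\cap H\cap N$ connected. This is possible
unless $z\in\pp\Omega\cap\pp H$ and $\nu(z)=e$, and such a point is good.
Then $\Omega\cap H\cap N\subset G$, and Lemma \ref{smp} gives a line of
symmetry $\{p\cdot e=\mu\}$. By symmetry, $\Omega\cap\{p\cdot e<\mu\}$ is
connected and unbounded. It meets $G$, so it contains a point of $J$. At that
point $u$ equals its reflection, which contradicts goodness.
\end{proof}

\subsection{Caps and pockets}
A \emph{chord} is an open segment contained in $\tO$ with endpoints on
$\Gamma$. It divides $\tO$ into a bounded and an unbounded component. The
next lemma adapts to domains with holes a fact used in \cite{RS,RRS}.

\begin{lemma}\label{cap}
Let $D$ be the bounded component cut off by a chord, and let
$H=\{p\cdot e<\lambda\}$ be a half-plane whose boundary contains the chord.
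Then $D\cap H\subset\Omega$ and all points of $\overline{D\cap H}$ are
$(e,\lambda)$-good. Consequently, for each $p\in\Gamma$ the half-line
$\{p+t\nu(p):t>0\}$ lies in $\tO$.
\end{lemma}

\begin{proof}
Lemma \ref{mp} applies to $G=D\cap H\cap\Omega$ with $J=\emptyset$. If a hole
met $D\cap H$, minimizing $p\cdot e$ on the intersection would give a point
of $\overline G\cap\pp\Omega$ with $\nu=-e$, which is not good. Finally, a
normal half-line returning to $\Gamma$ would contain a chord issuing from
$p$. For one of the two choices of $H$ we would have
$p\in\overline{D\cap H}$ and $\pp_eu(p)=0$, which is impossible.
\end{proof}

A \emph{pocket} is a connected component of $\tO\cap\Int\hK$.

\begin{lemma}\label{pocket}
Let $\Pi$ be a pocket. Then $u>0$ in $\Pi$, and there are a unit vector $e$
and $\lambda\in(-\infty,+\infty]$ such that
$\hK\subset\{p\cdot e\le\lambda\}$ and all points of $\Pi$ are weakly
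$(e,\lambda)$-good. If $\hK\neq\R^2$, then $\lambda$ can be taken finite.
\end{lemma}

\begin{proof}
Take increasing closed convex polygons $P_n$, with vertices in $K$, whose
interiors exhaust $\Int\hK$. Fix $z_0\in\Pi$ and a proper path
$\beta:[0,\infty)\to\tO$ starting at $z_0$. If $\hK\ne\R^2$, choose $\beta$
to be eventually outside $\hK$. The components $\Pi_n$ of
$\tO\cap\Int P_n$ containing $z_0$ increase to $\Pi$.

Let $b_n$ be the last point of $\beta$ in $\overline{\Pi_n}$. Since the
vertices of $P_n$ are in $K$, this point lies on a chord contained in an edge
of $P_n$, and the whole chord lies in $\overline{\Pi_n}$. After $b_n$, the
path goes to infinity on the side of the chord opposite to $\Pi_n$. So
$\Pi_n$ lies on the bounded side. Let $e_n$ be the outer normal of the edge
and $\lambda_n=b_n\cdot e_n$. By Lemma \ref{cap}, $\Pi_n\subset\Omega$ and
its points are $(e_n,\lambda_n)$-good; in particular none is a zero of $u$.
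Pass to a subsequence with $e_n\to e$ and $\lambda_n\to\lambda$. If
$\hK\ne\R^2$, the points $b_n$ are bounded, so $\lambda$ is finite.
\end{proof}

\section{The case when the convex hull is large}

This section is devoted to the following statement.

\begin{proposition}\label{large}
Assume that $\nabla u$ is bounded and that $\hK$ contains a half-plane. Then
$\Omega$ is a half-plane and $u=\varphi(d)$ with $\varphi'>0$.
\end{proposition}

\begin{lemma}\label{mono}
If $\hK$ contains a half-plane, then $\pp_eu>0$ in $\overline\Omega$ for some
unit vector $e$.
\end{lemma}

\begin{proof}
Suppose first that $\hK=\R^2$. Then $\tO$ is a pocket, and by Lemma
\ref{pocket} $u$ is nondecreasing in some direction $e$. By Lemma \ref{smp},
either $\pp_eu>0$ in $\overline\Omega$, or $u$ is symmetric about a line
orthogonal to $e$. In the second case $\pp_eu\equiv0$, so $\Gamma$ is a line,
contrary to $\hK=\R^2$.

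Otherwise we may assume $\hK=\{y\le0\}$. In Lemma \ref{pocket} we must have
$e=e_2=(0,1)$ and $\lambda\ge0$. Hence $K$ contains the vertical half-line
below each of its points. Since $K$ is path connected and projects onto the
$x$-axis, $\Omega$ is bounded from below in every vertical strip of finite
width. By Sard's theorem we can assume that the $y$-axis misses the holes and
is transversal to $\Gamma$. It then meets $\overline\Omega$ in a half-line
$J_0=\{0\}\times[y_0,\infty)$, and $u_y(0,y_0)>0$.

Let $\Lambda$ be the set of $\lambda$ such that all points of $J_0$ are
$(e_2,\lambda)$-good. It is an open interval containing $(-\infty,y_0]$. Fix
$\lambda\in\Lambda$. For small $\varepsilon>0$ and
$e=(\sin\varepsilon,\cos\varepsilon)$, all points of $J_0$ are
$(e,\lambda)$-good. The function $p\cdot e$ is unbounded above on $\hK$,
hence on $K$. So there are points $(x_n,y_n)\in K\cap\{p\cdot e>\lambda\}$
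with $x_n\to+\infty$. The sets
\[
G_n=\Omega\cap\{0<x<x_n\}\cap\{p\cdot e<\lambda\}
\]
are bounded and satisfy the hypothesis of Lemma \ref{mp} with $J\subset J_0$.
Letting $n\to\infty$ and then $\varepsilon\to0$, we find that all points of
$\Omega\cap\{x>0\}$ are weakly $(e_2,\lambda)$-good. The opposite tilt gives
the same in $\{x<0\}$.

The domain has no horizontal line of symmetry, because $J_0$ is a half-line.
If $\lambda^*=\sup\Lambda$ were finite, all points would be weakly
$(e_2,\lambda^*)$-good, hence good by Lemma \ref{smp}. Then
$\lambda^*\in\Lambda$, which is absurd. So $\Lambda=\R$, and Lemma \ref{smp}
gives $u_y>0$ in $\overline\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
We use the Liouville argument of \cite{BCN2}; compare \cite{FV,RRS}. By Lemma
\ref{mono}, $\theta$ is a bounded $C^1$ function on $\overline\Omega$. By
\eqref{CR}, the field $|\nabla u|^2\nabla\theta=(-Q_y,Q_x)$ is divergence
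free and tangent to $\pp\Omega$. Testing with $\theta\eta_n^2$ gives
\[
\int_\Omega\eta_n^2|\nabla u|^2|\nabla\theta|^2
\le4\int_\Omega\theta^2|\nabla u|^2|\nabla\eta_n|^2\longrightarrow0 .
\]
So $\nabla u$ never vanishes and has constant direction, and the conclusion
follows.
\end{proof}

\section{The case when $\sup F<1/2$}

Here no bounded solution is available for comparison, and we work with $Q$
instead.

\begin{proposition}\label{sub}
Assume that $\nabla u$ is bounded and $w_0:=\inf W>0$. Then $\Omega$ is a
half-plane and $u$ is parallel.
\end{proposition}

\begin{proof}
Let $M=\sup|\nabla u|$.

\smallskip
{\bf Step 1: $Q\ge0$ and $K$ is convex.} For bounded solutions, estimates of
this kind are proved in \cite{RSW} by compactness. On $\{Q\le0\}$ we have
$|\nabla u|^2=2W(u)+2|Q|\ge2w_0+2|Q|$. Let $Q_-=\max(-Q,0)$. Taking
$\psi=\eta_n^2Q_-$ in \eqref{flux} gives
\[
\int_{\{Q<0\}}\eta_n^2\frac{|\nabla Q|^2}{|\nabla u|^2}
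\le4\int_{\{Q<0\}}\frac{Q^2}{|\nabla u|^2}|\nabla\eta_n|^2
\le M^2\int_{\R^2}|\nabla\eta_n|^2\longrightarrow0 .
\]
Thus $Q_-$ is constant, hence zero, and $\kappa=\pp_\nu Q\ge0$. Therefore $K$
is an unbounded convex set, and $\Theta:=\int_\Gamma\kappa\in[0,\pi]$. As
there are finitely many holes, $\int_{\pp\Omega}\kappa<\infty$.

\smallskip
{\bf Step 2: a finite Dirichlet integral.} Put $q=w_0/2$. On $\{Q\le q\}$ we
have $w_0\le|\nabla u|^2\le M^2$. Take $\psi=\eta_n^2(q-Q)_+$ in
\eqref{flux}. Using $Q\ge0$ and Young's inequality,
\[
\int_{\{Q<q\}}\eta_n^2\frac{|\nabla Q|^2}{|\nabla u|^2}
\le2q\int_{\pp\Omega}\kappa+\frac{4q^2}{w_0}\int_{\R^2}|\nabla\eta_n|^2 .
\]
Hence $\widetilde Q=\min(Q,q)$ satisfies
$\int_\Omega|\nabla\widetilde Q|^2<\infty$.

\smallskip
{\bf Step 3: conclusion.} Since $K$ is convex, for large $r$ the set
$I_r=\Omega\cap\pp B_r$ is a single arc joining the two ends of $\Gamma$. By
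Step 2 there are radii $r_k\to\infty$ with
\[
\Big(\int_{I_{r_k}}|\nabla\widetilde Q|\Big)^2
\le2\pi r_k\int_{I_{r_k}}|\nabla\widetilde Q|^2\longrightarrow0 .
\]
As $Q$ vanishes at the endpoints, $Q<q$ on $I_{r_k}$ for large $k$. So $u$
has no critical point on this arc, and \eqref{CR} yields
\[
\int_{I_{r_k}}|\nabla\theta|\le\frac1{w_0}\int_{I_{r_k}}|\nabla Q|
\longrightarrow0 .
\]
At the endpoints $\nabla u=\nu$. Thus $\nu$ has the same limit at both ends
of $\Gamma$, that is, $\Theta\in2\pi\mathbb Z$. Hence $\Theta=0$, the set $K$
is a half-plane, and Proposition \ref{large} applies.
\end{proof}

\section{A parallel solution at infinity}

In this section $\nabla u$ is bounded. Let $\varphi$ solve
\begin{equation}\label{ode}
\varphi''+f(\varphi)=0,\qquad\varphi(0)=0,\quad\varphi'(0)=1 .
\end{equation}
Our goal is the following counterpart of \cite[Proposition 6.1]{RRS}.

\begin{proposition}\label{flat}
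The function $\varphi$ is defined on $[0,\infty)$ and $\varphi'>0$. For each
$t<L:=\sup\varphi$, the set $\{u>t\}$ contains arbitrarily large discs.
\end{proposition}

Parametrize $\Gamma$ by arc length as $\gamma:\R\to\R^2$, with $\tO$ on the
left, and write $\gamma'=(\cos\tau,\sin\tau)$ with $\tau$ continuous. For
$s<t$ let $\vartheta(s,t)$ be the argument of $\gamma(t)-\gamma(s)$, chosen
to be continuous on $\{s\le t\}$ with $\vartheta(s,s)=\tau(s)$. By Lemma
\ref{cap}, no inner normal half-line meets $\Gamma$. So neither
$\vartheta(s,t)-\tau(s)$ nor $\tau(t)-\vartheta(s,t)$ is ever congruent to
$\pi/2$ modulo $2\pi$. Both therefore stay in $(-3\pi/2,\pi/2)$, and
\[
-3\pi<\tau(t)-\tau(s)<\pi\qquad\text{for }s<t .
\]
Thus $\tau$ is bounded, and after a rotation we may assume
\begin{equation}\label{tail}
-\frac\pi2\le\liminf_{s\to+\infty}\tau(s)\le
\limsup_{s\to+\infty}\tau(s)\le\frac\pi2 .
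\end{equation}

\begin{lemma}\label{compact}
Let $s_n\to+\infty$, and let either $r_n\equiv1$ or $r_n\to0^+$. Put
\[
\gamma_n(s)=\frac{\gamma(s_n+r_ns)-\gamma(s_n)}{r_n},\qquad
u_n(z)=\frac{u(\gamma(s_n)+r_nz)}{r_n}.
\]
Assume that the curvatures of $\gamma_n$ are uniformly bounded on intervals
that exhaust $\R$. Then a subsequence of $\gamma_n$ converges in $C^2_{loc}$
to a proper embedding $\gamma_\infty$ with nondecreasing first coordinate. In
the domain $\Omega_\infty$ to its left, $u_n$ converges locally uniformly to
a nonnegative solution with bounded gradient and $c=1$. The nonlinearity is
$f$ if $r_n\equiv1$, and $0$ if $r_n\to0$.
\end{lemma}

\begin{proof}
A subsequence converges in $C^1_{loc}$ to a unit speed curve
$\gamma_\infty=(X,Y)$ with Lipschitz derivative, and $X'\ge0$ by
\eqref{tail}. On an interval where $X$ is constant, $Y'\equiv1$ or
$Y'\equiv-1$; so $\gamma_\infty$ is injective. If $X$ is bounded along an
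end, then $X'\to0$ and $|Y|\to\infty$ there; so $\gamma_\infty$ is proper.

Fix $R$, and choose $S$ with $|\gamma_\infty|>3R$ outside $(-S,S)$. For large
$n$, the points of the arc $\gamma_n([-S,S])$ nearest to a given $z\in B_R$
are not endpoints. Let $\Omega_n^R$ be the set of $z\in B_R$ lying on the
inner normal half-line of one of these nearest points. By Lemma \ref{cap},
and because $\gamma(s_n)$ moves away from the holes, $\Omega_n^R$ is
contained in the rescaled copy of $\Omega$.

The arcs have bounded curvature and converge in $C^1$ to an embedded arc, so
they have tubular neighborhoods of a fixed width. Hence $\Omega_n^R$
converges to $\Omega_\infty\cap B_R$, and its boundary in $B_R$ is uniformly
of class $C^{1,1}$. On $\Omega_n^R$, the functions $u_n$ and
$\Delta u_n=-r_nf(r_nu_n)$ are uniformly bounded and uniformly Lipschitz.
Lemma \ref{reg} and interior estimates give local $C^{2,\alpha}$ bounds for
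$u_n$ and $\gamma_n$. A diagonal argument ends the proof.
\end{proof}

\begin{lemma}\label{curv}
The curvature of $\gamma$ is bounded on $[0,\infty)$.
\end{lemma}

\begin{proof}
We blow up as in \cite[Section 3]{RRS}. Suppose that
$|\kappa(\sigma_n)|\to\infty$, so that $\sigma_n\to+\infty$. Let $s_n$
maximize $(1-|s-\sigma_n|)|\kappa(s)|$ on $|s-\sigma_n|\le1$, and let
$r_n=1/|\kappa(s_n)|$. The curvature of $\gamma_n$ has modulus $1$ at $0$,
and modulus at most $2$ for $|s|\le|\kappa(\sigma_n)|/2$. Lemma \ref{compact}
gives a solution for $f\equiv0$ in a domain whose boundary is connected,
unbounded and not straight. This contradicts Proposition \ref{sub}, since
$W\equiv1/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
The function $m(e)=\liminf_{s\to+\infty}\gamma(s)\cdot e/s$ is continuous on
the unit circle, and $m(e_1)\ge0\ge m(-e_1)$ by \eqref{tail}. So $m(e)=0$ for
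some $e$ with $e\cdot e_2\ge0$. Put $Z(s)=\gamma(s)\cdot e$.

Given $\varepsilon>0$, we have $Z(s)\ge-\varepsilon s-C_\varepsilon$ for
$s\ge0$, and $Z(\sigma)\le\varepsilon\sigma$ for some arbitrarily large
$\sigma$. Let $s_\varepsilon$ minimize $Z(s)+5\varepsilon|s-\sigma|$ on
$[0,\infty)$. If $\sigma$ is large enough, these two bounds give
$s_\varepsilon\ge\sigma/2\ge1/\varepsilon$. Moreover
\[
Z(s)\ge Z(s_\varepsilon)-5\varepsilon|s-s_\varepsilon|
\qquad\text{for all }s\ge0 .
\]
By Lemma \ref{curv}, we can apply Lemma \ref{compact} with $r_n\equiv1$ at
the points $s_\varepsilon$, $\varepsilon\to0$. The limit curve lies in
$\{p\cdot e\ge0\}$ and passes through the origin, so its normal there is
$\pm e$.

If the normal is $e$, the complement of $\Omega_\infty$ contains the
half-plane $\{p\cdot e<0\}$. If it is $-e$, then $e=\pm e_1$, because the
normal has second component $X'\ge0$. In that case the monotone function $X$
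has a global extremum at $0$, so $\gamma_\infty$ contains a half-line. Moving
the base points along this half-line and taking a diagonal sequence, we
obtain a new limit whose boundary is a line.

In both cases Proposition \ref{large} applies to the limit. So suitable
translates of $u$ converge, locally uniformly in a half-plane, to a parallel
solution with positive derivative. Its profile solves \eqref{ode}, and both
assertions follow.
\end{proof}

\section{Subsolutions in discs and gradient bounds}

We now build radial barriers and use them to prove the next result.

\begin{proposition}\label{btoa}
If $f$ is bounded and $F$ is bounded from below, then $\nabla u$ is bounded.
\end{proposition}

Call a pair $(a,\delta)$ \emph{admissible} if $a<1/2$, $\delta>0$, the
function $W(s)+\delta s$ takes some value smaller than $a$, and $a$ is a
regular value of this function. For fixed $\delta$, the last condition holds
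for almost every $a$. Let $t$ be the first zero of $W(s)+\delta s-a$. It is a
simple zero, so $f(t)>\delta$. The solution of
\begin{equation}\label{phi}
\phi''+f(\phi)=\delta,\qquad\phi(0)=0,\quad\phi'(0)=\sqrt{1-2a}
\end{equation}
satisfies $\frac12\phi'^2=W(\phi)+\delta\phi-a$. Hence it increases until a
finite time $T$ at which $\phi=t$ and $\phi'=0$. Redefine $\phi=t$ on
$[T,\infty)$, and put
\[
v_R(z)=\phi(R-|z|),\qquad|z|\le R,\qquad R\ge T+\delta^{-1}\max\phi' .
\]
This is a $C^{1,1}$ subsolution. Indeed, $\Delta v_R+f(v_R)$ equals
$\delta-\phi'/|z|\ge0$ for $|z|>R-T$, and equals $f(t)>0$ for $|z|<R-T$.
These functions replace the minimizers used in \cite[Section 7]{RRS}.

\begin{lemma}\label{slide}
Let $z_s$, $s\in[0,1]$, be a path with $\overline{B_R(z_s)}\subset\Omega$ for
$s<1$. If $u>t$ on $\overline{B_R(z_0)}$, then $u\ge v_R(\cdot-z_1)$ in
$B_R(z_1)$.
\end{lemma}

\begin{proof}
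At $s=0$ we have $u>v_R(\cdot-z_s)$ on the closed disc. Suppose that this
first fails at some $s<1$. By the strong maximum principle, the two functions
then agree at a point of $\pp B_R(z_s)$. That point is an interior zero of
$u$, so $\nabla u=0$ there. This is incompatible with
$u\ge v_R(\cdot-z_s)$ and $\phi'(0)>0$.
\end{proof}

The following estimate is essentially the one in \cite[Section 2]{RSW}.

\begin{lemma}\label{grad}
If $f(u)$ is bounded in $\Omega$, then $|\nabla u|\le C(1+d)$. If $u$ is
bounded, then so is $\nabla u$.
\end{lemma}

\begin{proof}
Let $z\in\Omega$, $d=d(z)$, $B=B_d(z)$ and $p\in\pp B\cap\pp\Omega$. Write
$u=h+w$ in $B$, with $h\ge0$ harmonic and $w=0$ on $\pp B$. Then
$|\nabla w|\le Cd$ in $\overline B$. So $h(p)=0$ and $|\nabla h(p)|\le1+Cd$.
Harnack's inequality along $[z,p]$ gives $h(z)\le2d(1+Cd)$, and therefore
$|\nabla h(z)|\le2h(z)/d\le4(1+Cd)$. For bounded $u$, use interior estimates
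where $d\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{btoa}]
Suppose first that $W$ takes a negative value. Fix an admissible pair with
$a<0$ and a corresponding radius $R$. By Lemma \ref{grad}, it suffices to
show that $u$ is bounded. If $u(z_n)\to\infty$, then $d(z_n)\to\infty$ by the
same lemma. Since $\Delta u$ is bounded, Harnack's inequality gives $u>t$ on
$\overline{B_R(z_n)}$ for large $n$. Move this disc straight towards a
nearest boundary point $p$ until it touches $p$. Lemma \ref{slide} gives
$1=\pp_\nu u(p)\ge\sqrt{1-2a}>1$, a contradiction.

It remains to treat the case $0\le W\le W_1<\infty$. Let $V=\log|Q|$ on
$\{Q<-1\}$ and $V=0$ in the rest of the plane. This function is locally
Lipschitz, and $V\le C\log(2+|z|)$ by Lemma \ref{grad}. On $\{Q<-1\}$, the
coefficient $b=|Q|/|\nabla u|^2$ lies between $1/(2+2W_1)$ and $1/2$. By
\eqref{flux},
\[
\int_{\{V>0\}}b\,\nabla V\cdot\nabla(V\eta)=0
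\]
for every compactly supported Lipschitz $\eta$. Put
$E(r)=\int_{B_r\cap\{V>0\}}b|\nabla V|^2$. The square of a standard cutoff
gives $E(r)\le C\log^2r$ for large $r$.

Every large circle meets $\Gamma$, where $V=0$. So Wirtinger's inequality
gives, for almost every large $r$,
\[
E(r)=\int_{\pp B_r\cap\{V>0\}}b\,V\pp_rV
\le Cr\int_{\pp B_r}|\nabla V|^2\le C'rE'(r).
\]
Unless $E\equiv0$, this forces $E$ to grow at least like a positive power of
$r$, which is impossible. Hence $V\equiv0$. Thus $Q\ge-1$ and
$|\nabla u|^2\le2W_1+2$.
\end{proof}

\section{Proof of the main theorem}

By Proposition \ref{btoa} we may assume that $\nabla u$ is bounded. In view
of Propositions \ref{large} and \ref{sub}, it is enough to reach a
contradiction when $\hK$ contains no half-plane and $\inf W\le0$.

\smallskip
{\bf Step 1: a tangent half-plane.} The set $\hK$ contains no line. Otherwise
it would be a strip, and the connected set $K$ would run to infinity in both
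directions of the strip and disconnect $\tO$.

Let $K^*$ be the closed convex hull of $\R^2\setminus\Omega$. It lies within
a bounded distance of $\hK$, so it contains no line either. Hence some linear
function tends to $-\infty$ at infinity in $K^*$, and attains its maximum on
$\R^2\setminus\Omega$. After a rigid motion,
\[
H=\{y>0\}\subset\Omega,\qquad0\in\pp\Omega,\qquad\nu(0)=e_2 .
\]

\smallskip
{\bf Step 2: for $0<t<L$, the set $\{u>t\}\setminus K^*$ contains arbitrarily
large discs.} By Proposition \ref{flat}, $u>t$ in a disc $B_\rho(z)$ with
$\rho$ as large as we wish. If $B_{\rho/2}(z)\subset\Int\hK$, this smaller
disc lies in a pocket. By Lemma \ref{pocket}, its reflection about
$\{p\cdot e=\lambda\}$ is disjoint from $\hK$, and $u>t$ on it. Otherwise, a
line through some point of $B_{\rho/2}(z)$ leaves $\hK$ on one side, and
$B_\rho(z)$ contains a disc of radius $\rho/4$ on the other side. In both
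cases, reducing the radius by a fixed amount gives a disc that avoids $K^*$.

\smallskip
{\bf Step 3: $u\ge\varphi(y)$ in $H$.} We have $W(\varphi)=\varphi'^2/2$, so
$W>0$ on $[0,L)$. Also $\inf_{[0,L)}W=0$. This is our assumption if
$L=\infty$, and it follows from $\varphi'^2/2\to W(L)$ if $L<\infty$.

Choose $s_n<L$ with $W(s_n)\to0$ and let $\delta_n=1/(n+ns_n)$. For large $n$
choose $a_n\in(W(s_n)+\frac1n,W(s_n)+\frac2n)$ with $(a_n,\delta_n)$
admissible. The profile $\phi_n$ given by \eqref{phi} has maximum
$t_n<s_n<L$. Since $\varphi'>0$, continuous dependence on the data shows that
$\phi_n\to\varphi$ locally uniformly on $[0,\infty)$.

Fix $n$ and let $R$ be large. The set
$\{z:\operatorname{dist}(z,K^*)>R\}$ is connected, being the complement of a
closed convex set without lines. It contains the points $(0,R')$ with $R'>R$.
By Step 2, it also contains the center of a closed disc of radius $R$ on
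which $u>t_n$. Lemma \ref{slide} gives
\[
u(z)\ge\phi_n\big(R-|z-(0,R)|\big)\qquad\text{in }B_R((0,R)).
\]
Let $R\to\infty$ and then $n\to\infty$.

\smallskip
{\bf Step 4: conclusion.} The solutions $u$ and $\varphi(y)$ are ordered in
$H$ and have the same value and gradient at the origin. By Hopf's lemma they
coincide in $H$. Then $u=0$ and $|\nabla u|=1$ on $\pp H$, so $\Gamma=\pp H$
and $\hK$ is a half-plane. This contradiction proves Theorem \ref{main}.
\qed

\section{Two counterexamples}

\subsection{Proof of Theorem \ref{examples}(i)}
We look for $u=|z|^2/4+\RE G(z)$ with $G$ holomorphic. The boundary
conditions make $G''dz^2$ real along the boundary; for this complex-analytic
point of view see \cite{KSV}. We prescribe this differential in a half-plane
and solve for the conformal map.

Let $\mathbb H=\{\zeta=\xi+i\eta:\xi>0\}$ and $\rho=\sqrt{4+\eta^2}$.
Consider the problem
\begin{equation}\label{robin}
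\Delta h=0\ \text{ in }\mathbb H,\qquad
-h_\xi+\rho\sinh h=2\rho^{-2}\ \text{ on }\pp\mathbb H .
\end{equation}
The function $0$ is a subsolution. The function
$\bar h=\RE(\zeta+2)^{-1}$ is a supersolution, since on $\pp\mathbb H$ we
have $-\bar h_\xi\ge-\rho^{-2}$ and $\rho\sinh\bar h\ge4\rho^{-2}$. Solve
\eqref{robin} in half-discs, with zero data on the circular part, by
minimizing the associated convex functional. The solutions lie between $0$
and $\bar h$ by comparison. Letting the radius tend to infinity gives a
solution $h\in C^\infty(\overline{\mathbb H})$ with $0\le h\le\bar h$. The
boundary condition excludes zeros of $h$ on $\pp\mathbb H$.

The boundary values of $h$ are in $L^2$, so $h=\RE\mathcal H$ for a function
$\mathcal H$ in the Hardy space $H^2(\mathbb H)$, smooth up to the boundary.
Define $\Phi$ by $\Phi'=(\zeta+2)e^{\mathcal H}$, and put
$\theta=\arg(\zeta+2)+\operatorname{Im}\mathcal H$. On $\pp\mathbb H$, the
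Cauchy--Riemann equations and \eqref{robin} give
\begin{equation}\label{turn}
\theta_\eta=2\rho^{-2}+h_\xi=\rho\sinh h>0 .
\end{equation}
Since $\operatorname{Im}\mathcal H\in L^2(\pp\mathbb H)$, the increasing
function $\theta(i\eta)$ tends to $\pm\pi/2$ as $\eta\to\pm\infty$. As
$\theta$ is the Poisson integral of its boundary values, $|\theta|<\pi/2$ in
$\overline{\mathbb H}$. Thus $\RE\Phi'>0$, and $\Phi$ is injective on the
convex set $\overline{\mathbb H}$.

We have $|\Phi'|\ge2$. So $\Gamma=\Phi(\pp\mathbb H)$ is a complete curve with
positive curvature and total curvature $\pi$. It bounds an unbounded strictly
convex set $K$, with outer normal $\nu=e^{i\theta}$. The domain
$\Omega=\Phi(\mathbb H)$ lies in $\R^2\setminus K$. Since $|\Phi'|\ge2$,
every smooth path in $\R^2\setminus K$ starting in $\Omega$ lifts to
$\mathbb H$. Hence $\Omega=\R^2\setminus K$.

Define $G$ in $\Omega$, up to an affine function, by
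\[
G''(\Phi(\zeta))=\frac{4-\zeta^2}{2\Phi'(\zeta)^2}
=\frac12\,\frac{2-\zeta}{2+\zeta}\,e^{-2\mathcal H(\zeta)} .
\]
Then $u=|z|^2/4+\RE G$ satisfies $\Delta u=1$ and $u_x-iu_y=\bar z/2+G'$.
Along $\Gamma$ we have $\Phi'=\rho e^{h+i\theta}$ and $4-\zeta^2=\rho^2$, so
by \eqref{turn}
\[
\frac d{d\eta}(u_x-iu_y)=-\frac i2\overline{\Phi'}+\frac{i\rho^2}{2\Phi'}
=-i\rho\sinh h\;e^{-i\theta}=\frac d{d\eta}e^{-i\theta}.
\]
We can therefore choose the affine function so that $\nabla u=\nu$ and $u=0$
on $\Gamma$. The eigenvalues of $D^2u$ are $\frac12\pm|G''|\in[0,1]$.
Integrating along the normal half-lines, which cover $\Omega$, gives
$d\le u\le d+d^2/2$. \qed

\subsection{Proof of Theorem \ref{examples}(ii)}
Let $\Omega=\{2x+y^2>0\}$. For $s\ge0$ put
\[
\sigma=2x-s+\frac{y^2}{1+s},\qquad\text{so that}\qquad
|\nabla\sigma|^2=-4\sigma_s,\quad\Delta\sigma=\frac2{1+s}.
\]
For $(x,y)\in\overline\Omega$, the function $\sigma$ has a unique zero
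$s=\lambda(x,y)\ge0$. It depends smoothly on the point and vanishes exactly
on $\pp\Omega$.

\smallskip
{\bf Step 1: a solution of the equation.} Consider the integrals
\[
I_m=\int_0^\lambda\frac{s^m\sigma^{m+1}}{\sqrt{1+s}}\,ds,\qquad m\ge0,
\]
which are parabolic versions of those in the classical potential theory of
ellipsoids \cite{Dy}. Both $I_m$ and $\nabla I_m$ vanish on $\pp\Omega$. The
identities for $\sigma$ give
\[
\frac{\Delta(\sigma^{m+1})}{\sqrt{1+s}}
=-4(m+1)\,\pp_s\Big(\frac{\sigma^m}{\sqrt{1+s}}\Big).
\]
For $m\ge1$, an integration by parts yields $\Delta I_m=4m(m+1)I_{m-1}$. For
$m=0$ there is a boundary term. Since $\nabla\lambda\cdot\nabla\sigma=4$ at
$s=\lambda$, we get
\[
\Delta I_0=\Big(4-\frac4{\sqrt{1+\lambda}}\Big)+\frac4{\sqrt{1+\lambda}}=4 .
\]
With $\rho=\sqrt{s\sigma}$ and $J_1$ the Bessel function, define
\[
u=\frac14\sum_{m\ge0}\frac{(-1)^mI_m}{4^m\,m!\,(m+1)!}
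=\frac12\int_0^\lambda\frac{\rho J_1(\rho)}{s\sqrt{1+s}}\,ds .
\]
The series converges in $C^2_{loc}(\overline\Omega)$. Hence $\Delta u=1-u$ in
$\Omega$, and $u=|\nabla u|=0$ on $\pp\Omega$.

\smallskip
{\bf Step 2: an integral formula.} Fix $(x,y)\in\Omega$ and let
$D=\max_{[0,\lambda]}\rho$. For $0<t<D$ consider the cubic
\[
N_t(s)=(1+s)(s\sigma-t^2)=-s^3+(2x-1)s^2+(2x+y^2-t^2)s-t^2 .
\]
It is negative at $0$ and positive somewhere in $(0,\lambda)$. So its roots
are $-s_0<0<s_1<s_2$, with
\begin{equation}\label{viete}
s_0s_1s_2=t^2,\qquad s_1+s_2=2x-1+s_0 .
\end{equation}
From the classical formula
$\rho J_1(\rho)=\frac2\pi\int_0^\rho t\sin t\,(\rho^2-t^2)^{-1/2}dt$ and
Fubini's theorem,
\[
u=\int_0^Dv(t)\sin t\,dt,\qquad
v(t)=\frac t\pi\int_{s_1}^{s_2}\frac{ds}{s\sqrt{N_t(s)}} .
\]
Substituting $r=s_0/s$ and writing $r_i=s_0/s_i$, we obtain
\[
v(t)=\frac1\pi\int_{r_2}^{r_1}\sqrt{\frac r{1+r}}\,
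\frac{dr}{\sqrt{(r_1-r)(r-r_2)}}\in(0,1),
\]
which also justifies the use of Fubini's theorem. Recall the elementary
identity
\[
\frac1\pi\int_a^b\frac{dr}{(r+k)\sqrt{(r-a)(b-r)}}=\frac1{\sqrt{(a+k)(b+k)}},
\qquad 0\le a<b,\ k>0 .
\]
On the interval $(0,1)$ it gives
$\sqrt{r/(1+r)}=1-\frac1\pi\int_0^1\sqrt{k/(1-k)}\,(r+k)^{-1}dk$. Inserting
this in $v$ and using the identity again on $(r_2,r_1)$,
\begin{equation}\label{v}
v(t)=1-\frac1\pi\int_0^1\sqrt{\frac k{1-k}}\,
\frac{dk}{\sqrt{k^2+(r_1+r_2)k+r_1r_2}} .
\end{equation}

\smallskip
{\bf Step 3: $0<u<2$.} Since $N_t(-1)=-y^2\le0$, we have $s_0\ge1$. For
$s\le-1$, the value $N_t(s)$ is nondecreasing in $t$. Hence $s_0$ is
nonincreasing in $t$. By \eqref{viete}, $s_1s_2$ is strictly increasing and
$s_1+s_2$ is nonincreasing. Therefore
\[
r_1+r_2=\frac{s_0(s_1+s_2)}{s_1s_2}\qquad\text{and}\qquad
r_1r_2=\frac{s_0^2}{s_1s_2}
\]
are strictly decreasing in $t$. By \eqref{v}, $v$ is continuous and strictly
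decreasing on $(0,D)$.

For $a\in(0,1)$, write $\{v>a\}=(0,\ell(a))$. Then
\[
u=\int_0^1\big(1-\cos\ell(a)\big)\,da .
\]
The function $\ell$ is continuous and takes every value in $(0,D)$. So the
integrand lies strictly between $0$ and $2$ on a set of positive measure, and
$0<u<2$. \qed

\begin{thebibliography}{99}

\bibitem{BCN} H. Berestycki, L. Caffarelli, L. Nirenberg, \emph{Monotonicity
for elliptic equations in unbounded Lipschitz domains}, Comm. Pure Appl.
Math. 50 (1997), 1089--1111.

\bibitem{BCN2} H. Berestycki, L. Caffarelli, L. Nirenberg, \emph{Further
qualitative properties for elliptic equations in unbounded domains}, Ann.
Scuola Norm. Sup. Pisa 25 (1997), 69--94.

\bibitem{BF} N. Beuvin, A. Farina, \emph{Serrin's overdetermined problems on
epigraphs}, arXiv:2502.04812.

\bibitem{DPW} M. del Pino, F. Pacard, J. Wei, \emph{Serrin's overdetermined
problem and constant mean curvature surfaces}, Duke Math. J. 164 (2015),
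2643--2722.

\bibitem{Dy} F. W. Dyson, \emph{The potentials of ellipsoids of variable
densities}, Quart. J. Pure Appl. Math. 25 (1891), 259--288.

\bibitem{FV} A. Farina, E. Valdinoci, \emph{Flattening results for elliptic
PDEs in unbounded domains with applications to overdetermined problems},
Arch. Ration. Mech. Anal. 195 (2010), 1025--1058.

\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, \emph{Symmetry and related
properties via the maximum principle}, Comm. Math. Phys. 68 (1979), 209--243.

\bibitem{HN} F. Hamel, N. Nadirashvili, \emph{Shear flows of an ideal fluid
and elliptic equations in unbounded domains}, Comm. Pure Appl. Math. 70
(2017), 590--608.

\bibitem{HHP} L. Hauswirth, F. H\'elein, F. Pacard, \emph{On an
overdetermined elliptic problem}, Pacific J. Math. 250 (2011), 319--334.

\bibitem{KLT} D. Khavinson, E. Lundberg, R. Teodorescu, \emph{An
overdetermined problem in potential theory}, Pacific J. Math. 265 (2013),
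85--111.

\bibitem{KSV} D. Khavinson, A. Solynin, D. Vassilev, \emph{Overdetermined
boundary value problems, quadrature domains and applications}, Comput.
Methods Funct. Theory 5 (2005), 19--48.

\bibitem{KKS} N. Korevaar, R. Kusner, B. Solomon, \emph{The structure of
complete embedded surfaces with constant mean curvature}, J. Differential
Geom. 30 (1989), 465--503.

\bibitem{Mo} L. Modica, \emph{A gradient bound and a Liouville theorem for
nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985), 679--684.

\bibitem{RRS} A. Ros, D. Ruiz, P. Sicbaldi, \emph{A rigidity result for
overdetermined elliptic problems in the plane}, Comm. Pure Appl. Math. 70
(2017), 1223--1252. Numbering refers to arXiv:1505.05707.

\bibitem{RRS2} A. Ros, D. Ruiz, P. Sicbaldi, \emph{Solutions to
overdetermined elliptic problems in nontrivial exterior domains}, J. Eur.
Math. Soc. 22 (2020), 253--281.

\bibitem{RS} A. Ros, P. Sicbaldi, \emph{Geometry and topology of some
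overdetermined elliptic problems}, J. Differential Equations 255 (2013),
951--977.

\bibitem{RSW} D. Ruiz, P. Sicbaldi, J. Wu, \emph{Modica type estimates and
curvature results for overdetermined elliptic problems}, arXiv:2306.03658.

\bibitem{Sa} M. Sakai, \emph{Null quadrature domains}, J. Analyse Math. 40
(1981), 144--154.

\bibitem{Se} J. Serrin, \emph{A symmetry problem in potential theory}, Arch.
Rational Mech. Anal. 43 (1971), 304--318.

\bibitem{Si} P. Sicbaldi, \emph{New extremal domains for the first eigenvalue
of the Laplacian in flat tori}, Calc. Var. Partial Differential Equations 37
(2010), 329--344.

\bibitem{Tr} M. Traizet, \emph{Classification of the solutions to an
overdetermined elliptic problem in the plane}, Geom. Funct. Anal. 24 (2014),
690--720.

\bibitem{WW} K. Wang, J. Wei, \emph{On Serrin's overdetermined problem and a
conjecture of Berestycki, Caffarelli and Nirenberg}, Comm. Partial
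Differential Equations 44 (2019), 837--858.

\end{thebibliography}

\end{document}
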